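\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dent}{\mathfrak{h}}
\newcommand{\Haus}{\dim_{\mathrm{H}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Entropy growth for convolutions on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 37A35, secondary: 28A80, 37C45, 60B15.}
\keywords{convolution, entropy, toral endomorphism, sumset, Hausdorff dimension.}

\begin{abstract}
We extend the convolution theorem of Lindenstrauss, Meiri and Peres from the circle to every surjective endomorphism of every torus, under the same sharp entropy condition. The extension follows from a contraction inequality: for an irreducible endomorphism, convolving with an invariant measure of entropy $h$ divides the gap to maximal entropy by at least $1+ch/\log(2+1/h)$. No hyperbolicity, conformality or ergodicity is assumed. Consequences include the limiting entropy of the convolution powers of any invariant measure, and exponential convergence to full dimension for sums of invariant sets.
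\end{abstract}

\maketitle

\section{Introduction}\label{intro}

An endomorphism of a torus respects addition, so the convolution of two invariant measures is invariant, as is the sum of two invariant sets. The effect of these operations on entropy has been studied since the work of Furstenberg \cite{Fu} and Berg \cite{Be}. Convolution cannot decrease entropy. The basic problem is to decide when it must increase it, and whether repeated convolution drives it to its maximum.

For the map $x\mapsto px$ of the circle this was settled by Lindenstrauss, Meiri and Peres \cite{LMP}. They proved that if $\nu_1,\nu_2,\dots$ are ergodic invariant measures whose normalised entropies $h_i$ satisfy
\begin{equation}\label{lmp}
\sum_i\frac{h_i}{|\log h_i|}=\infty,
\end{equation}
then the entropy of $\nu_1*\cdots*\nu_n$ tends to $\log p$. They also showed that \eqref{lmp} cannot be weakened. Their proof conditions on all but finitely many digits and then convolves on the finite kernels of the maps $x\mapsto p^kx$. An automorphism has no such kernels. As far as we know, the corresponding problem on higher dimensional tori has remained open, even for the convolution powers of a single measure under a hyperbolic automorphism of $\T^4$ with two expanding eigenvalues. The purpose of this paper is to solve it for all toral endomorphisms.

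A second approach to entropy growth comes from fractal geometry. Hochman's inverse theorems \cite{H1,H2} say, roughly, that a convolution fails to gain entropy only if, at most scales, one measure is concentrated near a subspace along which the other is uniform. Varj\'u \cite{Va} proved quantitative growth estimates on the line, and Rapaport \cite{Ra} and Rapaport and Ren \cite{RR} obtained versions for diagonal non-conformal scalings. In higher dimensions such theorems leave open the possibility that growth stops along a subspace. On a torus that subspace could be irrational, for example a weak unstable direction, and could change with the measure and the scale. We show that rational subspaces are the only obstruction, with constants which do not depend on the measures.

Throughout, $A$ is a $d\times d$ integer matrix with $\det A\neq0$, acting on $\T^d=\R^d/\Z^d$. Measures on $\T^d$ are $A$-invariant Borel probability measures, not necessarily ergodic, and $h(\mu)$ is the Kolmogorov--Sinai entropy. The topological entropy is $h(A)=\sum_{|\lambda|>1}\log|\lambda|$, where $\lambda$ runs over the eigenvalues with multiplicity, see \cite{Wa}. The \emph{deficit} of $\mu$ is
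\[
D(\mu)=h(A)-h(\mu).
\]
We call $A$ \emph{irreducible} if its characteristic polynomial is irreducible over $\mathbb{Q}$, and \emph{hyperbolic} if it has no eigenvalue of modulus one. If $K$ is an invariant subtorus, then $h_K(\mu)$ denotes the entropy of the image of $\mu$ on $\T^d/K$. Finally, let
\[
\varphi(s)=\frac{s}{\log(2+1/s)},\qquad \psi(s)=s\log(2+1/s),\qquad \varphi(0)=\psi(0)=0.
\]
Both functions are continuous and strictly increasing, $\psi$ is concave, and
\begin{equation}\label{phi}
\varphi(2s)\le4\varphi(s),\qquad \varphi(\psi(s))\le Cs
\end{equation}
for an absolute constant $C$.

\section{Results}\label{results}

\subsection{Entropy growth for irreducible endomorphisms}

The main inequality is simplest when there are no invariant subtori to consider.

\begin{thm}\label{main}
Let $A$ be irreducible with $h(A)>0$. There is $c=c(A)>0$ such that, for all invariant measures $\mu$ and $\nu$,
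\[
D(\mu*\nu)\le\frac{D(\mu)}{1+c\,\varphi(h(\nu))}.
\]
\end{thm}

In particular $h(\mu*\nu)>h(\mu)$ unless $h(\nu)=0$ or $\mu$ already has maximal entropy. The theorem includes automorphisms with eigenvalues on the unit circle. It is a special case of Theorem \ref{general} below. Iterating it, starting from $\mu=\delta_0$, gives the convolution theorem with an exponential rate.

\begin{cor}\label{iterate}
Let $A$ be irreducible with $h(A)>0$. There is $c=c(A)>0$ such that, for all invariant measures $\nu_1,\nu_2,\dots$,
\[
D(\nu_1*\cdots*\nu_n)\le h(A)\exp\Big(-c\sum_{i=1}^n\varphi(h(\nu_i))\Big).
\]
In particular, if $\sum_i\varphi(h(\nu_i))=\infty$, then $h(\nu_1*\cdots*\nu_n)\to h(A)$.
\end{cor}

For $d=1$ the last assertion is \cite[Theorem 1.1]{LMP}. In Section \ref{examples} we show that the function $\varphi$ is optimal in both results, for every irreducible hyperbolic $A$.

\subsection{General endomorphisms}

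When $A$ is reducible, all the measures may live on one invariant subtorus, so the hypothesis has to involve algebraic factors. For an invariant subtorus $G$ define the \emph{deficit along $G$} by
\[
D_G(\mu)=h(A|_G)-\big(h(\mu)-h_G(\mu)\big).
\]
Thus $D_{\T^d}=D$.

\begin{thm}\label{general}
Let $G$ be an invariant subtorus with $h(A|_G)>0$. There is $c=c(A,G)>0$ with the following property. Given invariant measures $\mu,\nu_1,\dots,\nu_n$, let
\[
\tau=\inf_K\sum_{i=1}^n\varphi\big(h_K(\nu_i)-h_G(\nu_i)\big),
\]
where $K$ runs over the invariant subtori of $G$ with $h(A|_K)<h(A|_G)$. Then
\[
D_G(\mu*\nu_1*\cdots*\nu_n)\le\frac{D_G(\mu)}{1+c\tau}.
\]
\end{thm}

This is proved in Sections \ref{geometry} and \ref{generalproof}. Repeated eigenvalues and Jordan blocks are allowed. Theorem \ref{main} is the case $G=\T^d$ and $n=1$, since irreducibility forces $K=\{0\}$.

In general there are infinitely many choices of $K$. For limit theorems, however, no uniformity in $K$ needs to be assumed.

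\begin{thm}\label{limit}
Let $\nu_1,\nu_2,\dots$ be invariant measures and put $\sigma_n=\nu_1*\cdots*\nu_n$. There is a smallest invariant subtorus $G$ such that $\sum_i\varphi(h_G(\nu_i))<\infty$, and
\[
h(\sigma_n)-h_G(\sigma_n)\to h(A|_G).
\]
In particular:
\begin{itemize}
\item[(i)] If $\sum_i\varphi(h_K(\nu_i))=\infty$ whenever $\T^d/K$ has positive topological entropy, then $h(\sigma_n)\to h(A)$.
\item[(ii)] For every invariant measure $\nu$ we have $h(\nu^{*n})\to h(A|_G)$, where $G$ is the smallest invariant subtorus with $h_G(\nu)=0$.
\end{itemize}
\end{thm}

The proof is in Section \ref{limitproof}. By (ii), for a given $A$ the limit $\lim_n h(\nu^{*n})$ takes only finitely many values as $\nu$ varies.

\subsection{Sumsets and semigroups}

By an \emph{invariant set} we mean a non-empty compact set $X$ with $AX=X$, and we write $h(X)$ for its topological entropy. The next result extends \cite[Corollary 1.2]{LMP}. It is proved in Section \ref{setproof}.

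\begin{cor}\label{sets}
Let $A$ be irreducible with $h(A)>0$. There are $c,C>0$ such that, for all invariant sets $X_1,\dots,X_n$,
\[
h(A)-h(X_1+\cdots+X_n)\le C\exp\Big(-c\sum_i\varphi(h(X_i))\Big).
\]
If in addition $A$ is expanding or is a hyperbolic automorphism, then
\[
d-\Haus(X_1+\cdots+X_n)\le C\exp\Big(-c\sum_i\varphi(\Haus X_i)\Big).
\]
\end{cor}

Borel subgroups of the line can have any Hausdorff dimension in $[0,1]$, by a theorem of Erd\H{o}s and Volkmann \cite{EV}. If size is measured by entropy, the intermediate values disappear.

\begin{cor}
Let $A$ be irreducible and let $M\subseteq\T^d$ be a Borel additive semigroup containing $0$. Then $\sup\{h(\nu):\nu(M)=1\}$ is either $0$ or $h(A)$.
\end{cor}

\begin{proof}
If $\nu(M)=1$, then $\nu^{*n}(M)=1$ for every $n$. Now apply Corollary \ref{iterate}.
\end{proof}

\section{Entropy, variance and smoothing}\label{tools}

This section contains the four estimates on which the proof rests. We write $H$ for Shannon entropy, $\dent$ for differential entropy, $I$ for mutual information and $\KL$ for relative entropy, and we use their standard properties freely, see \cite{CT}. For a point $x$ of a Euclidean space, $[x]_\delta$ is the cell containing $x$ in a fixed grid of cubes of side $\delta$.

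Fix an invariant subtorus $G$. In this section and in Sections \ref{geometry} and \ref{generalproof}, constants named $c$ or $C$, with or without subscripts, depend only on $A$ and $G$. Terms written $O(\cdot)$ or $o(\cdot)$ may also depend on the measures.

\subsection{Digits and the unstable coordinate}

After an integral change of basis, $G=\T^k\times\{0\}$ and
\[
A=\begin{pmatrix}B&B'\\0&B''\end{pmatrix},
\]
where $B$ is $k\times k$. Let $E\subseteq\R^k$ be the unstable subspace of $B$, and put $m=\dim E$. Let $\pi\colon\R^k\to E$ be the projection along the other generalised eigenspaces. It commutes with $B$, and $h(A|_G)=\log|\det B|_E|$. The invariant subtori $K\subseteq G$ correspond to the $B$-invariant rational subspaces $V\subseteq\R^k$, and $h(A|_K)<h(A|_G)$ if and only if $E\not\subseteq V$.

Given an invariant measure $\nu$, let $(x_t)_{t\in\Z}$ be the stationary process with $x_{t+1}=Ax_t$ and $x_0$ distributed as $\nu$. Represent $x_t$ by $(y_t,z_t)\in[0,1)^k\times[0,1)^{d-k}$. The \emph{digits}
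\[
a_t=By_t+B'z_t-y_{t+1}
\]
lie in a finite subset of $\Z^k$ which does not depend on $\nu$. Define
\[
\xi_t=\pi y_t,\qquad \cF=\sigma(z_s:s\in\Z),\qquad \cP_t=\cF\vee\sigma(a_s:s<t).
\]
When $G=\T^d$ the $\sigma$-algebra $\cF$ is trivial, and it may help to keep this case in mind. For $N\ge0$,
\begin{equation}\label{ZN}
Z_N:=\sum_{t=0}^{N-1}B^{N-1-t}a_t=B^Ny_0-y_N+F_N,
\end{equation}
where $F_N$ is $\cF$-measurable. In particular $B^N\xi_0-\xi_N$ is $\cP_N$-measurable.

\begin{lma}\label{digits}
Let $V$ and $K$ correspond as above. Then
\begin{itemize}
\item[(i)] $H(Z_N\bmod V\mid\cF)\ge N\big(h_K(\nu)-h_G(\nu)\big)$ for every $N\ge1$;
\item[(ii)] $H([B^N\xi_0]_1\mid\cF)=N\big(h(\nu)-h_G(\nu)\big)+o(N)$.
\end{itemize}
\end{lma}

\begin{proof}
By the Abramov--Rokhlin formula, see \cite{Do},
\begin{equation}\label{AR}
h_K(\nu)-h_G(\nu)=\sup_\alpha\lim_{N\to\infty}\frac1N H\big(\alpha(x_0),\dots,\alpha(x_{N-1})\mid\cF\big),
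\end{equation}
where $\alpha$ runs over finite partitions of $\T^d/K$. It suffices to use partitions whose boundaries have measure zero.

The left side of (i) is subadditive in $N$, because $Z_{N+N'}$ is the sum of $B^{N'}Z_N$ and a time shift of $Z_{N'}$, and $\cF$ is shift invariant. So it is enough to prove (i) with an error $o(N)$, for fixed $V$. Splitting into generalised eigenspaces shows that, in $\R^k/V$,
\[
\max_{0\le t\le N}|B^tb|=O(N^k)\,(|b|+|B^Nb|).
\]
Record $y_0$ and $y_N$ to precision $N^{-k-1}$, which costs $O(\log N)$ in entropy. By \eqref{ZN} and the last display, this record, together with $\cF$ and $Z_N\bmod V$, determines the images of $x_0,\dots,x_N$ in $\T^d/K$ to within $O(1/N)$. It therefore predicts each $\alpha(x_t)$ with error probability $o(1)$, uniformly in $t$. By Fano's inequality the entropy in \eqref{AR} is at most $H(Z_N\bmod V\mid\cF)+o(N)$. This proves (i).

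The digit $a_0$ defines a finite partition of $\T^d$. Hence (i) and \eqref{AR}, with $K=\{0\}$, give $H(Z_N\mid\cF)=N(h(\nu)-h_G(\nu))+o(N)$. By \eqref{ZN},
\[
\pi(Z_N-F_N)=B^N\xi_0+O(1),\qquad (1-\pi)(Z_N-F_N)=O(N^k).
\]
So, given $\cF$, each of $Z_N\in\Z^k$ and $[B^N\xi_0]_1$ determines the other up to polynomially many choices. This proves (ii).
\end{proof}

From now on assume that $m\ge1$. By the Cayley--Hamilton theorem, on $E$ we have
\begin{equation}\label{CH}
B^{-j}=\sum_{l=0}^{m-1}\beta_{j,l}B^{-l}\quad(j\in\Z),\qquad
|\beta_{j,l}|\le\begin{cases}C\theta^j& j\ge0,\\ C^{|j|}& j<0,\end{cases}
\end{equation}
for some $\theta=\theta(B)<1$. Indeed, the $\beta_{j,l}$ are entries of the $j$th power of the companion matrix of $B^{-1}|_E$, whose spectral radius is less than one. For a linear functional $\ell$ on $E$ define
\[
L_\ell v=\big(\ell(v),\ell(B^{-1}v),\dots,\ell(B^{-(m-1)}v)\big)\in\R^m.
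\]

The next lemma is the arithmetic input. It says that every direction, rational or not, sees a fixed fraction of the entropy of some algebraic factor. The argument is a version of Garsia's separation lemma \cite{Ga}.

\begin{lma}\label{separation}
There is $C_1$ such that the following holds for all large $N$, with $\delta=e^{-C_1N}$. For every functional $\ell$ of norm one there is an invariant subtorus $K\subseteq G$ with $h(A|_K)<h(A|_G)$, depending only on $\ell$ and $N$, such that for every invariant $\nu$
\[
H([L_\ell\xi_0]_\delta\mid\cP_0)\ge\frac N2\big(h_K(\nu)-h_G(\nu)\big)-o(N).
\]
The error term is uniform in $\ell$.
\end{lma}

\begin{proof}
Extend $\ell$ and $L_\ell$ to $\R^k$ by composing with $\pi$. Choose $C_2\ge1$ so that $2|Z_N|\le e^{C_2N}$ always, and so that $L_\ell B^N=M_NL_\ell$ for a matrix $M_N$ of norm at most $e^{C_2N}$. This is possible by \eqref{CH}. Put $\eta=e^{-(k+1)C_2N}$ and
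\[
\Lambda=\{b\in\Z^k:|b|\le e^{C_2N},\ |L_\ell b|_\infty\le\eta\}.
\]
Let $V$ be the span of $\Lambda\cup B\Lambda\cup\dots\cup B^{k-1}\Lambda$. It is rational and $B$-invariant, and we let $K$ be the corresponding subtorus.

By \eqref{CH}, $V$ has a basis of integer vectors $b$ with $|b|\le Ce^{C_2N}$ and $|\ell(b)|\le C\eta$. Cramer's rule, applied to a non-zero integer minor, shows that the coordinates of a unit vector of $V$ in this basis are at most $Ce^{kC_2N}$ in absolute value. So $|\ell|\le Ce^{-C_2N}<1$ on the unit vectors of $V$. Since $\ell$ has norm one on $E$, we conclude that $E\not\subseteq V$.

Two possible values of $Z_N$ with the same $[L_\ell Z_N]_\eta$ differ by an element of $\Lambda$. Hence $[L_\ell Z_N]_\eta$ determines $Z_N\bmod V$. Also
\[
L_\ell Z_N=M_NL_\ell\xi_0-L_\ell\xi_N+L_\ell F_N.
\]
With $C_1=(k+2)C_2$, stationarity and Lemma \ref{digits}(i) now give
\[
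N\big(h_K(\nu)-h_G(\nu)\big)\le 2H([L_\ell\xi_0]_\delta\mid\cF)+C.
\]

It remains to replace $\cF$ by $\cP_0$. Let $N'$ be a sufficiently large constant multiple of $N$. By \eqref{ZN}, the digits $a_0,\dots,a_{N'-1}$ and $\cF$ determine $\xi_0$ to within $\delta$. Therefore
\begin{align*}
I([L_\ell\xi_0]_\delta;\cP_0\mid\cF)&\le I(a_0,\dots,a_{N'-1};\cP_0\mid\cF)+C\\
&=H(a_0,\dots,a_{N'-1}\mid\cF)-N'H(a_0\mid\cP_0)+C.
\end{align*}
The last expression is $o(N)$ and does not involve $\ell$.
\end{proof}

\subsection{Information and variance}

We use twice the following standard comparison with the Hellinger distance, see for example \cite{BM}. If $f$ and $g$ are probability densities with $f\le\kappa g$, then
\begin{equation}\label{hellinger}
\KL(f\,\|\,g)\le C\log(2+\kappa)\int(\sqrt f-\sqrt g)^2.
\end{equation}
It follows by integrating $s\log s-s+1\le C\log(2+\kappa)(\sqrt s-1)^2$, which holds for $0\le s\le\kappa$.

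Let $W\in\R^m$ have independent coordinates, each with density $q(x)=2\cos^2(\pi x)$ on $[-1/2,1/2]$. The next lemma is the source of the logarithm in $\varphi$.

\begin{lma}\label{variance}
Let $U,U'\in\R^m$ be independent and identically distributed, and independent of $W$. If $|U-U'|_\infty\le2m$ almost surely, then
\[
I(U;U+W)\le C\psi\big(\Ex|U-U'|^2\big).
\]
\end{lma}

\begin{proof}
The left side is at most the sum of the corresponding quantities for the coordinates. So suppose that $U$ is real, with mean zero and variance $s>0$, and that $|U|\le2m$. Put $s'=\min\{s,1/2\}$ and $g=(1-s')q+s'q_0$, where $q_0$ is the uniform density on $[-2m-1,2m+1]$. Then $q(\cdot-U)\le(C/s')g$. Since $\sqrt q$ is Lipschitz with compact support, and $\|q-g\|_1\le2s'$,
\[
\int\big(\sqrt{q(\cdot-U)}-\sqrt g\big)^2\le C(U^2+s').
\]
Finally $I(U;U+W)\le\Ex\KL(q(\cdot-U)\,\|\,g)$, and \eqref{hellinger} bounds this by $C\psi(s)$.
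\end{proof}

\subsection{Smoothed entropy}\label{smoothing}

Give $E$ an arbitrary inner product, with norm $|\cdot|_*$, in which $B$ has operator norm at most a given constant $C_0$. It will be important that the constants $c$ and $C$ below depend on the inner product only through $C_0$.

Let $\gamma$ be the probability density proportional to $(1+|x|_*)^{-m-4}$ convolved with a non-zero, non-negative Schwartz function whose Fourier transform is supported in $\{|\zeta|_*\le1/(2C_0)\}$. Let $\Gamma',\Gamma_0,\Gamma_1,\dots$ be independent with density $\gamma$. They have finite third moments. Put
\[
\Gamma=\sum_{j\ge0}B^{-j}\Gamma_j,
\]
so that $B\Gamma$ has the law of $\Gamma+B\Gamma'$.

Let $X$ be a bounded random vector in $E$, let $\varepsilon$ be a fair sign, and take these and the noise to be independent. Write $f$ for the density of $X+\Gamma$. For $u\in E$ define
\begin{align*}
S(X)&=\dent(X+\Gamma),&\Delta(X)&=I(\Gamma';X+\Gamma+B\Gamma'),\\
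g_X(u)&=S(X+\varepsilon u)-S(X),&J_X(u)&=\int\frac{(\partial_uf)^2}{f}.
\end{align*}
All four are unchanged by translating $X$, and $0\le g_X\le\log2$. The Fisher information $J_X$ is a positive semidefinite quadratic form. Both $\Delta$ and $J$ are convex in the law of $X$, so they do not increase when an independent vector is added to $X$. Since $\dent(X+B\Gamma)=h(A|_G)+S(B^{-1}X)$, we have
\begin{equation}\label{increment}
\Delta(X)=h(A|_G)+S(B^{-1}X)-S(X),
\end{equation}
and hence
\begin{equation}\label{twopoint}
\Delta(X)-\Delta(X+\varepsilon u)=g_X(u)-g_{B^{-1}X}(B^{-1}u).
\end{equation}
We also have
\begin{equation}\label{discrete}
S(X)=H([X]_1)+O(1),
\end{equation}
with an error which may depend on the inner product but not on $X$. Indeed, $S(X)\le H([X+\Gamma]_1)+O(1)$ and $S(X)-\dent(\Gamma)\ge I([X]_1;[X+\Gamma]_1)$, while each of $[X]_1$ and $[X+\Gamma]_1$ has bounded entropy given the other, because $\Gamma$ has a finite first moment.

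\begin{lma}\label{fisher}
For every $X$ as above,
\begin{itemize}
\item[(i)] $\Delta(X)\le C\tr J_X$;
\item[(ii)] $cJ_X(u)\le g_X(u)\le CJ_X(u)$ whenever $|u|_*\le C_0$.
\end{itemize}
\end{lma}

\begin{proof}
The density $f$ is the convolution of $(1+|x|_*)^{-m-4}$ with a positive measure, so
\begin{equation}\label{tempered}
f(x+y)\le(1+|y|_*)^{m+4}f(x).
\end{equation}
For any $u$ we have $\int(\sqrt{f(\cdot-u)}-\sqrt f)^2\le\int(\partial_u\sqrt f)^2\le|u|_*^2\tr J_X$. By \eqref{hellinger} and \eqref{tempered},
\[
\Delta(X)\le\Ex\KL\big(f(\cdot-B\Gamma')\,\|\,f\big)\le C\,\Ex(1+|B\Gamma'|_*)^3\,\tr J_X,
\]
which proves (i).

For (ii), put $f_\pm=f(\cdot\pm u)$ and $b=f_+-f_-$. Then
\[
g_X(u)=\int\frac{f_++f_-}{2}\,\rho\Big(\frac{b}{f_++f_-}\Big),
\]
where $\rho(r)=\frac12(1+r)\log(1+r)+\frac12(1-r)\log(1-r)$ lies between $r^2/2$ and $r^2$. By \eqref{tempered}, $g_X(u)$ is therefore comparable to $\int b^2/f$. Since $b=\int_{-1}^1\partial_uf(\cdot+su)\,ds$, the Cauchy--Schwarz inequality and \eqref{tempered} give $\int b^2/f\le CJ_X(u)$.

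For the converse, let $\chi$ be a smooth function equal to $1$ on $\{|\zeta|_*\le1/(2C_0)\}$ and supported in $\{|\zeta|_*\le1/C_0\}$. With the convention $\widehat f(\zeta)=\int f(x)e^{-i\langle x,\zeta\rangle}dx$, we have $\partial_uf=k_u*b$, where
\[
\widehat{k_u}(\zeta)=\chi(\zeta)\frac{\langle u,\zeta\rangle}{2\sin\langle u,\zeta\rangle}.
\]
As $|\langle u,\zeta\rangle|\le1$ on the support of $\chi$, the functions $k_u$ form a bounded family in the Schwartz class. So $|k_u|*f\le Cf$ by \eqref{tempered}, and
\[
(\partial_uf)^2\le(|k_u|*f)\,\big(|k_u|*(b^2/f)\big)\le Cf\,\big(|k_u|*(b^2/f)\big).
\]
Dividing by $f$ and integrating gives $J_X(u)\le C\int b^2/f$.
\end{proof}

\section{Proofs}

The proof of Theorem \ref{general} has two parts. In Section \ref{geometry} we choose an inner product on $E$, depending on the measures $\nu_i$, in which they jointly have variance at least $c\tau$ in every direction at the unit scale. In Section \ref{generalproof} we turn this variance into entropy. Decomposing a measure into two-point measures and summing the gain over scales follows Varj\'u \cite{Va}. Compare also the variance summation method of Kittle and Kogler, see \cite{KK}. Theorem \ref{limit} and Corollary \ref{sets} are proved in Sections \ref{limitproof} and \ref{setproof}.

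\subsection{Choosing the inner product}\label{geometry}

Let $\nu_1,\dots,\nu_n$ and $\tau$ be as in Theorem \ref{general}. A superscript $i$ marks the objects associated with $\nu_i$. The following proposition is similar in spirit to Forster's theorem on isotropic position \cite{Fo}, although we do not use that result.

\begin{prop}\label{balance}
There are an inner product on $E$ and random vectors $w_1,\dots,w_n$ in $E$ with the following properties, where $C_0$ and $c$ depend only on $A$ and $G$.
\begin{itemize}
\item[(a)] $B$ has operator norm at most $C_0$, and $|B^{-j}w_i|_*\le C_0$ for all $j\ge0$.
\item[(b)] For every positive semidefinite quadratic form $Q$ on $E$,
\[
\sum_{i=1}^n\sum_{j=0}^{m-1}\Ex\,Q(B^{-j}w_i)\ge c\tau\tr Q.
\]
\item[(c)] For all $t,j\ge0$, the law of $B^t\xi_0^i$ given $\cF^i$ is a mixture of translates of the measures $\frac12(\delta_{B^{-j}w}+\delta_{-B^{-j}w})$. Averaged over $\cF^i$, the mixing variable $w$ has the law of $w_i$.
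\end{itemize}
\end{prop}

\begin{proof}
We build a list of functionals $\ell_1,\ell_2,\dots$, common to all the measures, which begins with a fixed basis $\ell_1,\dots,\ell_m$ of the dual of $E$. A list of length $s\ge m$ defines a norm and $\sigma$-algebras
\[
\|v\|_s=\max_{l\le s}|L_{\ell_l}v|_\infty,\qquad
\cO_s^i=\cP_0^i\vee\sigma\big(L_{\ell_l}\xi_0^i+W_l^i:l\le s\big),
\]
where the $W_l^i$ are copies of $W$, independent of each other and of the processes. Let $v_s^i$ be the difference of two conditionally independent samples of $\xi_0^i$ given $\cO_s^i$. The coordinates of $W$ lie in $[-1/2,1/2]$, so $\|v_s^i\|_s\le1$ almost surely.

Let $c_1>0$ be a small constant, to be chosen. If there is a functional $\ell$ with
\begin{equation}\label{bad}
\max_{\|v\|_s\le1}|L_\ell v|_\infty=2m\qquad\text{and}\qquad\sum_{i=1}^n\Ex|L_\ell v_s^i|^2<c_1\tau,
\end{equation}
then put $\ell_{s+1}=\ell$. Otherwise stop. We claim that the procedure stops. The reason is that each step refines the norm by a definite amount while revealing little information, and Lemma \ref{separation} does not allow this to continue.

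Suppose that it runs for $r$ steps, with $r$ large, and put
\[
u_i=\frac1r\sum_{s=m}^{m+r-1}\Ex|L_{\ell_{s+1}}v_s^i|^2,\qquad\text{so that}\qquad\sum_iu_i<c_1\tau.
\]
Apply Lemma \ref{variance} conditionally on each $\cO_s^i$. The chain rule and the concavity of $\psi$ give
\begin{equation}\label{upper}
I(\xi_0^i;\cO_{m+r}^i\mid\cP_0^i)\le Cr\,\psi(u_i)+O(1).
\end{equation}

On the other hand, each step at least halves the volume of the unit ball. To see this, let $\lambda$ be a coordinate of $L_{\ell_{s+1}}$ whose maximum on the unit ball of $\|\cdot\|_s$ is $2m$. Normalise volume as $d\lambda$ times the volume of sections, and let $a$ be the volume of the section $\lambda=0$. The ball contains a double cone of volume $4a$. By the Brunn--Minkowski inequality the central section is the largest, so the part of the ball where $|\lambda|\le1$ has volume at most $2a$.

It follows that some $\ell_s$ with $s\le m+r$ has Euclidean norm at least $c2^{r/m}$. Put $\ell=\ell_s/|\ell_s|$, $N=\lfloor c_2r\rfloor$ and $\delta=e^{-C_1N}$, where $c_2$ is so small that $|\ell_s|\ge1/\delta$ for large $r$. Then $\cO^i_{m+r}$ determines $[L_\ell\xi_0^i]_\delta$ up to boundedly many choices. By Lemma \ref{separation}, there is one subtorus $K$, admissible in the definition of $\tau$, such that for all $i$
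\begin{equation}\label{lower}
I(\xi_0^i;\cO_{m+r}^i\mid\cP_0^i)\ge\frac{c_2r}{2}\big(h_K(\nu_i)-h_G(\nu_i)\big)-o(r).
\end{equation}
Combining \eqref{upper}, \eqref{lower} and \eqref{phi} gives
\[
\varphi\big(h_K(\nu_i)-h_G(\nu_i)\big)\le Cu_i+o(1)\qquad(r\to\infty).
\]
Summing over $i$ yields $\tau\le Cc_1\tau+o(1)$. Choose $c_1=1/(2C)$. Since \eqref{bad} forces $\tau>0$, this is impossible for large $r$, and the claim follows.

Let $\|\cdot\|$, $\cO^i$ and $v^i$ be the objects at the last step, and put $w_i=v^i/2$. By John's theorem there is an inner product with $|v|_*\le\|v\|\le\sqrt m\,|v|_*$. By \eqref{CH} we have $\|B^{-j}v\|\le C\|v\|$ for all $j\ge-1$, which gives (a).

Since \eqref{bad} has no solution, homogeneity shows that for every $\ell$
\[
\sum_i\sum_{j<m}\Ex\,\ell(B^{-j}w_i)^2\ge c\tau\max_{|v|_*\le1}\ell(v)^2.
\]
Writing $Q$ as a sum of squares of functionals gives (b).

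For (c), let $\xi,\xi'$ be the two samples defining $v^i$. Given $\cO^i$, the variable $\xi_0^i$ has the law of $(\xi+\xi')/2+\varepsilon w_i$, where $\varepsilon$ is an independent fair sign. By stationarity, $\xi_{t+j}^i$ has the same kind of decomposition given a $\sigma$-algebra containing $\cP_{t+j}^i$. Finally, $B^t\xi_0^i-B^{-j}\xi_{t+j}^i$ is $\cP_{t+j}^i$-measurable by \eqref{ZN}.
\end{proof}

\subsection{Proof of Theorem \ref{general}: contraction of the deficit}\label{generalproof}

Use the inner product of Proposition \ref{balance} in Section \ref{smoothing}. Put $\nu_0=\mu$, take the processes associated with $\nu_0,\dots,\nu_n$ to be independent, and let
\[
X_{i,t}=B^t(\xi_0^0+\dots+\xi_0^i),\qquad\cF^*=\cF^0\vee\dots\vee\cF^n.
\]
Given $\cF^*$ the summands remain independent, and the law of $\xi_0^i$ depends only on $\cF^i$. Write $S_{i,t}$, $\Delta_{i,t}$, $g_{i,t}$ and $J_{i,t}$ for the values of $S$, $\Delta$, $g$ and $J$ at the conditional law of $X_{i,t}$ given $\cF^*$, averaged over $\cF^*$. For large $N$ let $\overline\Delta_i$, $\overline g_i$ and $\overline J_i$ be their averages over $1\le t\le N$.

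\medskip\noindent\emph{Step 1: the deficits.}
By \eqref{increment},
\[
\overline\Delta_i=h(A|_G)-\frac{S_{i,N}-S_{i,0}}{N}.
\]
We claim that, as $N\to\infty$,
\begin{equation}\label{ends}
\overline\Delta_0=D_G(\mu)+o(1),\qquad\overline\Delta_n\ge D_G(\mu*\nu_1*\cdots*\nu_n)-o(1).
\end{equation}
The first statement follows from \eqref{discrete} and Lemma \ref{digits}(ii). For the second, note that $x_t=\sum_ix_t^i$ is the process associated with the convolution. Its $\sigma$-algebra $\cF$ is contained in $\cF^*$, and its representative $y_0$ differs from $\sum_iy_0^i$ by an integer vector taking finitely many values. Hence
\[
H([X_{n,N}]_1\mid\cF^*)\le H([B^N\xi_0]_1\mid\cF)+O(1),
\]
and we apply \eqref{discrete} and Lemma \ref{digits}(ii) again.

\medskip\noindent\emph{Step 2: the gain from one measure.}
Fix $1\le i\le n$ and put
\[
\Phi_j=\Ex\,\overline g_{i-1}(B^{-j}w_i)\qquad(j\ge0).
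\]
We have $X_{i,t}=X_{i-1,t}+B^t\xi_0^i$. So Proposition \ref{balance}(c), the convexity of $\Delta$ and \eqref{twopoint} give, for all $t\ge1$ and $j\ge0$,
\[
\Delta_{i-1,t}-\Delta_{i,t}\ge\Ex\big[g_{i-1,t}(B^{-j}w_i)-g_{i-1,t-1}(B^{-j-1}w_i)\big].
\]
Averaging over $t$ and using $0\le g\le\log2$, we obtain
\begin{equation}\label{telescope}
\overline\Delta_{i-1}-\overline\Delta_i\ge\Phi_j-\Phi_{j+1}-\frac1N\qquad(j\ge0).
\end{equation}
By Proposition \ref{balance}(a) and Lemma \ref{fisher}(ii), $\Phi_j$ is comparable to $\Ex\,\overline J_{i-1}(B^{-j}w_i)$. Since $\overline J_{i-1}$ is a positive semidefinite quadratic form, \eqref{CH} gives
\[
\Phi_j\le C\theta^{2j}\sum_{l<m}\Phi_l.
\]
Thus there is an integer $R=R(A,G)$ with $\sum_{l<m}\Phi_{l+R}\le\frac12\sum_{l<m}\Phi_l$. Sum \eqref{telescope} over $l\le j<l+R$, and then over $0\le l<m$. This yields
\begin{equation}\label{gain}
\overline\Delta_{i-1}-\overline\Delta_i\ge\frac1{2mR}\sum_{l<m}\Phi_l-\frac1N\ge c\sum_{l<m}\Ex\,\overline J_{i-1}(B^{-l}w_i)-\frac1N.
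\end{equation}

\medskip\noindent\emph{Step 3: summing the gains.}
Fisher information does not increase under convolution, so $\overline J_{i-1}\ge\overline J_n$. Sum \eqref{gain} over $i$, and use Proposition \ref{balance}(b) followed by Lemma \ref{fisher}(i). We get
\[
\overline\Delta_0-\overline\Delta_n\ge c\tau\tr\overline J_n-\frac nN\ge c'\tau\,\overline\Delta_n-\frac nN,
\]
with $c'=c'(A,G)>0$. Letting $N\to\infty$ and using \eqref{ends} completes the proof. \qed

\subsection{Proof of Theorem \ref{limit}: the limiting subtorus}\label{limitproof}

Let $K_1,\dots,K_r$ be invariant subtori and let $K$ be the identity component of their intersection. The map $\T^d/K\to\prod_l\T^d/K_l$ has finite kernel, so $h_K\le\sum_lh_{K_l}$. By \eqref{phi},
\begin{equation}\label{sub}
\varphi(h_K(\nu))\le C_r\sum_{l=1}^r\varphi(h_{K_l}(\nu)),
\end{equation}
where $C_r$ depends only on $r$. The family of invariant subtori $K$ with $\sum_i\varphi(h_K(\nu_i))<\infty$ contains $\T^d$, and by \eqref{sub} it is closed under taking identity components of finite intersections. It therefore has a smallest element $G$.

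If $h(A|_G)=0$, then $h=h_G$ by Lemma \ref{digits}(ii), and the convergence is trivial. Otherwise let $\tau_n$ be the quantity $\tau$ of Theorem \ref{general} for $\nu_1,\dots,\nu_n$. By that theorem, with $\mu=\delta_0$, it suffices to show that $\tau_n\to\infty$.

Suppose not. The sequence $\tau_n$ is non-decreasing, so it is bounded. Using \eqref{phi} and the definition of $G$, we find proper invariant subtori $K_n$ of $G$ and a number $M<\infty$ with
\[
\sum_{i\le n}\varphi(h_{K_n}(\nu_i))\le M\qquad\text{for all }n.
\]
The identity components of $\bigcap_{n\ge r}K_n$ increase with $r$. So for all large $r$ they equal a fixed proper subtorus $K$ of $G$. By counting dimensions, for each such $r$ the subtorus $K$ is the identity component of an intersection of $d$ of the $K_n$ with $n\ge r$, repetitions allowed. Now \eqref{sub} gives $\sum_{i\le r}\varphi(h_K(\nu_i))\le dC_dM$ for all large $r$. This contradicts the minimality of $G$.

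In case (i) the factor $\T^d/G$ has zero topological entropy, so $h(A|_G)=h(A)$ and $h_G(\sigma_n)=0$. In case (ii) take $\nu_i=\nu$ and note that $h_G(\nu^{*n})\le nh_G(\nu)=0$. \qed

\subsection{Proof of Corollary \ref{sets}}\label{setproof}

If $\nu_i$ is supported on $X_i$, then $\nu_1*\cdots*\nu_n$ is supported on the invariant set $X_1+\dots+X_n$. So the first estimate follows from Corollary \ref{iterate} and the variational principle. By \eqref{phi}, the second estimate follows from the first once we know that every invariant set $X$ satisfies
\begin{equation}\label{dim}
d-C\big(h(A)-h(X)\big)\le\Haus X\le Ch(X).
\end{equation}
These bounds are standard, and we recall why they hold. Bowen balls of order $N$ and small radius, taken two-sided for an automorphism, have diameter at most $C\vartheta^N$ for some $\vartheta=\vartheta(A)<1$. This gives the upper bound. For the lower bound it suffices to show that $\Haus X\ge d-CD(\nu)$ for every ergodic $\nu$ on $X$.

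Suppose that $A$ is expanding and let $\eta>0$. By the Brin--Katok theorem \cite{BK}, there is a set $Y\subseteq X$ of positive measure such that, for all large $N$, every Bowen ball of order $N$ and of a fixed small radius meets $Y$ in measure at most $e^{-N(h(\nu)-\eta)}$. A ball of radius $r=\vartheta^N$ is covered by $O(r^de^{Nh(A)})$ such Bowen balls. It therefore meets $Y$ in measure $O(r^de^{N(D(\nu)+\eta)})$, and the mass distribution principle gives the bound.

Suppose that $A$ is a hyperbolic automorphism, with positive Lyapunov exponents $\chi_l$ of multiplicities $m_l$. By the Ledrappier--Young formula \cite{LY}, there are $0\le\gamma_l\le m_l$ such that $h(\nu)=\sum\chi_l\gamma_l$ and the unstable dimension of $\nu$ is $\sum\gamma_l$. This dimension is thus at least $\sum m_l-D(\nu)/\min\chi_l$. The same argument applies to $A^{-1}$. By \cite{BPS}, $\nu$ is exact dimensional and its dimension is the sum of its stable and unstable dimensions. This proves \eqref{dim}. \qed

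\section{Further comments and examples}\label{examples}

On the circle, the sharpness of \eqref{lmp} is proved in \cite{LMP}. Measures with rare non-zero digits show that the same threshold is sharp in every dimension.

\begin{prop}\label{sharp}
Let $A$ be irreducible and hyperbolic. There are constants $c,C,s_0>0$ and ergodic measures $\nu_p$, for $0<p\le1/2$, such that $cp\le\varphi(h(\nu_p))\le Cp$ and
\[
h(\nu_{p_1}*\cdots*\nu_{p_n})\le h(A)/2\qquad\text{whenever }p_1+\dots+p_n\le s_0.
\]
\end{prop}

\begin{proof}
Fix a non-zero $b\in\Z^d$, and let $(\omega_t)_{t\in\Z}$ be bounded, independent, identically distributed non-negative integers. With $\pi$ the projection onto the unstable subspace, put
\[
y_t=\sum_{j\ge0}\omega_{t+j}A^{-j-1}\pi b-\sum_{j\ge1}\omega_{t-j}A^{j-1}(1-\pi)b.
\]
This sequence is bounded and satisfies $Ay_t-y_{t+1}=\omega_tb$. So the law $\nu$ of $y_0\bmod\Z^d$ is invariant and ergodic. The vectors $y_0$ and $y_N$ differ from their representatives in $[0,1)^d$ by bounded integer vectors. The proof of Lemma \ref{digits} therefore gives
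\[
h(\nu)=\lim_{N\to\infty}\frac1NH\Big(\sum_{t=0}^{N-1}\omega_tA^{N-1-t}b\Big)\le H(\omega_0).
\]

Choose an eigenvalue $\lambda$ and an integer $r\ge1$ with $|\lambda|^r>2$. By irreducibility, a left eigenvector for $\lambda$ does not annihilate $b$. So the sum above determines $\sum_t\omega_t\lambda^{N-1-t}$. If $\omega_t\in\{0,1\}$, then this number and the $\omega_t$ with $r\nmid t$ determine the remaining $\omega_t$. In that case $h(\nu)\ge H(\omega_0)/r$.

Let $\nu_p$ be the measure obtained when $\omega_0$ equals $1$ with probability $p$ and $0$ otherwise. Then $h(\nu_p)$ is comparable to $p\log(1/p)$, so $\varphi(h(\nu_p))$ is comparable to $p$. The convolution $\nu_{p_1}*\cdots*\nu_{p_n}$ arises from the same construction, with $\omega_0$ of mean $s=\sum p_i$. Its entropy is at most $H(\omega_0)\le(1+s)\log(1+s)-s\log s$, which tends to $0$ with $s$.
\end{proof}

Taking $n=\lfloor s_0/p\rfloor$ copies of $\nu_p$ shows that Theorem \ref{main} fails if $\varphi$ is replaced by a function $\widetilde\varphi$ with $\widetilde\varphi(h)/\varphi(h)\to\infty$ as $h\to0$. Similarly, suppose that $h_i>0$ and $\sum_i\varphi(h_i)<\infty$. Use $\nu_{p_i}$ with $p_i=\varphi(h_i)/c$ for large $i$, and $\delta_0$ for the other indices. These are ergodic measures whose entropies are at least $h_i$ for all large $i$, yet the entropy of their convolutions never exceeds $h(A)/2$.

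We end with two limitations. Proposition \ref{sharp} uses hyperbolicity, and we have not addressed sharpness when $A$ has eigenvalues of modulus one. Also, \cite[Theorem 1.8]{LMP} treats joinings of full entropy on the circle, whereas our argument uses the independence of the summands and does not extend that theorem.

\end{document}
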